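\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gr}{Gr}

\title{Breaking zero-cycles on log terminal complete intersections}
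\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_K$ be a smooth proper variety over the maximal unramified extension of a $p$-adic field. We bound the degrees of generators of $\CH_0(X_K)$ in terms of the singularities of a model. If the model is a local complete intersection and its special fibre has log canonical threshold $\lambda>0$, then closed points of degree at most $1/\lambda$ generate. If the special fibre is an $F$-pure local complete intersection, rational points generate. These statements hold integrally, for every $p$ and in every dimension. As an application we extend a theorem of Koll\'ar on rationally connected reduction to singular special fibres. The proof deforms thickened multisections and uses no resolution of singularities.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be the maximal unramified extension of a $p$-adic field $K_0$, let $A$ be its valuation ring, $\pi$ a uniformiser of $K_0$, and $k=\overline{\F}_p$ the residue field of $A$. Throughout, $X$ is a proper flat $A$-scheme whose generic fibre $X_K$ is smooth and whose special fibre $X_1$ is a local complete intersection. We do not assume that $X$ is regular. We want to know which closed points are needed to generate $\CH_0(X_K)$.

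We measure the singularities of $X$ in an ambient space. A \emph{chart} is an \'etale morphism $U\to X$ together with a presentation
$$U=V(I)\subset \A^N_A,\qquad I=(f_1,\dots,f_c),\quad c\geq 1,$$
in which both fibres of $U$ have pure dimension $N-c$. Zariski open charts cover $X$ by \cite[Tag 00SY]{St}. We fix a finite family of charts covering $X_1$. For a prime divisor $E$ over a regular scheme $S$, lying on a normal birational model $S'$, we write $a(E)=1+\ord_E(K_{S'/S})$ for its log discrepancy. If $E$ lies over $\A^N_A$ and its centre is contained in the special fibre $U_1$, we set
$$a_X(E):=a(E)-c\ord_E(I),\qquad m(E):=\ord_E(\pi).$$
The \emph{log canonical threshold} of the special fibre is
$$\lambda(X):=\inf\ a_X(E)/m(E),$$
where the infimum runs over all our charts and all such $E$. For normal schemes in equal characteristic zero, inversion of adjunction \cite{EM04} identifies this number with the usual threshold, which is positive exactly for log terminal singularities. Here we take the formula as the definition. Our main result is:

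\begin{theorem}\label{main}
\begin{enumerate}
\item If $\lambda(X)>0$, then $\CH_0(X_K)$ is generated by closed points of degree at most $1/\lambda(X)$. More precisely, only the degrees $m(E)$ with $a_X(E)=1$ are needed.
\item Let $Z\subset X_1$ be a closed subset such that $a_X(E)\geq 2$ for every $E$ whose centre lies over $Z$. Then $\CH_0(X_K)$ is generated by closed points which specialise outside $Z$.
\end{enumerate}
\end{theorem}

In other words, the degrees of the generators are multiplicities of crepant divisors, and zero-cycles can be moved away from terminal singularities. The same method gives a criterion which involves only the special fibre.

\begin{theorem}\label{fpure}
\begin{enumerate}
\item If $X_1$ is $F$-pure, then $\CH_0(X_K)$ is generated by $K$-rational points.
\item If $X_1$ is $F$-rational and $Y\subset X_1$ is a dense open subset, then $\CH_0(X_K)$ is generated by the $K$-rational points which specialise into $Y$.
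\end{enumerate}
\end{theorem}

For example, by Fedder's criterion \cite{Fe83}, part (1) applies to every smooth hypersurface $F=0$ in $\PP^r_K$ such that $F$ has coefficients in $A$ and $F^{p-1}\notin(\pi,x_0^p,\dots,x_r^p)$. This includes all Calabi--Yau hypersurfaces whose Hasse invariant is a unit, with no further condition on the reduction.

\begin{corollary}\label{kollar}
Assume that $X$ is projective, that $X_1$ is connected and $F$-rational, and that the smooth locus of $X_1$ contains a very free rational curve. Then $\deg:\CH_0(X_K)\to\Z$ is an isomorphism.
\end{corollary}

For smooth $X_1$ this is a theorem of Koll\'ar \cite{Ko04}.

The closest earlier results concern regular models. Saito and Sato \cite{SS10} use them to show that $\CH_0(X_K)/n$ is finite for $n$ prime to $p$. Kerz, Esnault and Wittenberg \cite{KEW16} compare one-cycles on such a model with zero-cycles on $X_1$, again away from $p$, and conjecture that at $p$ one should use the thickenings of $X_1$. L\"uders \cite{Lu20} proves the surjectivity half of this for smooth models over Witt rings with $p>2$, assuming the Gersten conjecture. Moving lemmas for one-cycles on models are proved by Gabber, Liu and Lorenzini \cite{GLL13}. Resolution of singularities in positive characteristic has recently been announced (see \cite{PS26}). We do not use it. Note that the bound in Theorem \ref{main} does not involve the multiplicities of a resolution, only those of crepant divisors.

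Our starting point is the viewpoint of \cite{Lu20} that thickened zero-cycles should be algebraized. We do this in families. A closed point of degree $m$ extends to a multisection $\Spec A[s]/(P)\to X$ with $P$ an Eisenstein polynomial. Modulo $\pi^e$, multisections form an algebraic set over $k$. Counting equations bounds its dimension from below. Log discrepancies bound from above the dimension of the locus where $P$ remains Eisenstein (Key lemma \ref{key}). For $m>1/\lambda(X)$ the two bounds force the multisection to deform to a disconnected one. We algebraize this deformation (Proposition \ref{algebraization}) and turn it into a rational equivalence (Proposition \ref{curves}).

\begin{remark}
The outline is that of Mori's bend-and-break \cite{Mo79}. The relation between jets and discrepancies is due to Musta\c t\u a \cite{Mu01} and Ein, Lazarsfeld and Musta\c t\u a \cite{ELM04}, and in positive characteristic to Zhu \cite{Zh17} and Ishii and Reguera \cite{IR17}. Section \ref{arcs} adapts one half of it to mixed characteristic. There the valuation ring has to vary together with the arc, as in Serre's mass formula \cite{Se78}. Deformations of arcs on complex singularities are studied by Koll\'ar and N\'emethi \cite{KN15}.
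\end{remark}

Our motivation is the following problem of Colliot-Th\'el\`ene, which is also the motivation of \cite{Lu20}.

\begin{quest}[{\cite[Question 1.4(g)]{Co95}}]\label{CT}
For a smooth projective variety over a $p$-adic field, is the Chow group of zero-cycles of degree zero, modulo its maximal divisible subgroup, the sum of a finite group and a free $\Z_p$-module of finite rank?
\end{quest}

A positive answer would make $\CH_0/n$ finite for all $n$. A $p$-adic field has finitely many extensions of each degree, and the class of a point modulo $n$ is locally constant. So this finiteness amounts to a bound on the degrees of generators modulo $n$. Theorem \ref{main} bounds their ramification, wild ramification included, after unramified base change. \emph{We do not answer Question \ref{CT}.} We need a hypothesis on a model, and our argument does not descend to a finite residue field. Section \ref{open} discusses both gaps.

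\section{Arcs and some calculations}\label{arcs}
Let $O$ be the ring of integers of a $p$-adic field with residue field $\F_{q_0}$. The letter $q$ denotes a power of $q_0$, and $O_q$ is the unramified extension of $O$ with residue field $\F_q$. In this section $S$ is a regular integral scheme of finite type over $O$, which may be flat over $O$ or of characteristic $p$. Its local rings at closed points of characteristic $p$ all have the same dimension $n$.

\begin{definition}
An \emph{arc} on $S$ over $\F_q$ is an isomorphism class of triples $(B,s,\gamma)$. Here $B$ is a complete discrete valuation ring with a local homomorphism $O_q\to B$ inducing an isomorphism of residue fields, $s$ is a uniformiser of $B$, and $\gamma:\Spec B\to S$ is an $O$-morphism. Its \emph{$M$-jet} is the isomorphism class of its reduction modulo $s^{M+1}$. Its \emph{centre} is the induced point of $S(\F_q)$.
\end{definition}

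Every element of $B$ is uniquely a sum $\sum_{j\geq0}[a_j]s^j$ with Teichm\"uller coefficients. We call the $a_j\in\F_q$ its \emph{digits}. For an ideal or an effective divisor on $S$, we write $\ord_\gamma$ for the valuation of its pullback to $B$.

\begin{lemma}\label{digits}
Let $y\in S(\F_q)$, and let $u_1,\dots,u_n$ be a regular system of parameters of the complete local ring $R$ of $S\otimes_OO_q$ at $y$. Taking the digits $(a_{ij})_{j\geq1}$ of $\gamma^*u_i$ is a bijection from the set of arcs with centre $y$ to the set of all families $(a_{ij})_{1\leq i\leq n,\,j\geq 1}$ in $\F_q$. Two such arcs have the same $M$-jet if and only if their digits agree for $j\leq M$.
\end{lemma}
\begin{proof}
Given $(a_{ij})$, the elements $u_i-\sum_j[a_{ij}]s^j$ together with $s$ form a regular system of parameters of $R[[s]]$. The quotient of $R[[s]]$ by the first $n$ of them is therefore a complete discrete valuation ring with uniformiser $s$. It defines an arc with the given digits. It surjects onto the ring of any other arc with these digits, and a surjection of discrete valuation rings is an isomorphism. Its reduction modulo $s^{M+1}$ depends only on the digits with $j\leq M$, and determines them.
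\end{proof}

There is thus a measure $\mu_S$ on the set of arcs over $\F_q$ for which the arcs with a given $M$-jet have mass $q^{-nM}$. It does not depend on a choice of parameters. The arcs with a given centre have mass $1$.

\begin{lemma}\label{blowup}
Let $T\subset S$ be a regular integral closed subscheme of characteristic $p$ and codimension $r\geq 1$. Let $\sigma:S'\to S$ be its blow-up, with exceptional divisor $E$. For every non-negative measurable function $\varphi$ on the arcs centred in $T$,
$$\int \varphi\,d\mu_S=\int\varphi(\sigma\circ\gamma)\,q^{-(r-1)\ord_\gamma E}\,d\mu_{S'}(\gamma),$$
where the second integral runs over the arcs centred in $E$.
\end{lemma}
\begin{proof}
Fix a centre $y\in T(\F_q)$, and choose parameters with $T=V(u_1,\dots,u_r)$. The arcs contained in $T$, and those contained in $E$, form null sets. The remaining arcs correspond bijectively under $\sigma$.

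Consider one of them. Put $j=\min_{i\leq r}\ord_\gamma u_i$, and renumber so that $u_1$ attains the minimum. Then $j$ is the order of its lift along $E$. Put $u_i'=u_i/u_1$ for $2\leq i\leq r$. Up to constants, $u_1,u_2',\dots,u_r',u_{r+1},\dots,u_n$ are parameters at the centre of the lift. For $M\geq j$ we define two sets of arcs, by requiring the following data to be those of the given arc:
\begin{enumerate}
\item[(a)] the digits of $u_1,\dots,u_r$ up to index $M+j$, and those of $u_{r+1},\dots,u_n$ up to index $M$;
\item[(b)] the centre on $S'$, the digits of $u_1$ up to index $M+j$, and those of $u_2',\dots,u_r'$ and $u_{r+1},\dots,u_n$ up to index $M$.
\end{enumerate}
By Lemma \ref{digits}, applied to $S$ and to $S'$, each of these data determines the $O_q[s]$-algebra $B/s^{M+1}$. In this algebra $u_1/s^j$ is a unit and $u_i/s^j=u_i'\cdot(u_1/s^j)$. Hence each of (a) and (b) is equivalent to giving this algebra with its elements $u_1/s^j,\dots,u_r/s^j,u_{r+1},\dots,u_n$. So the two sets correspond under $\sigma$.

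Their measures are $q^{-nM-rj}$ on $S$ and $q^{-nM-j}$ on $S'$. The ratio is $q^{-(r-1)j}$, and sets of this kind generate the Borel sets.
\end{proof}

\begin{proposition}\label{count}
Let $Z\subsetneq S$ be a closed subset of characteristic $p$. Let $\mathfrak a_1,\dots,\mathfrak a_t$ be non-zero ideals on $S$, and let $\Sigma\subset(\mathbb N\cup\{\infty\})^t$. Let $b$ be an integer with the following property: whenever $E$ is a prime divisor over $S$ centred in $Z$ and $j\geq1$ satisfies $(j\ord_E\mathfrak a_i)_i\in\Sigma$, we have $j\,a(E)\geq b$.

Then the set $\mathcal P_q$ of arcs over $\F_q$ centred in $Z$ with $(\ord_\gamma\mathfrak a_i)_i\in\Sigma$ satisfies
$$\mu_S(\mathcal P_q)\leq C\,q^{\,n-b}$$
for a constant $C$ independent of $q$.
\end{proposition}
\begin{proof}
Let $\sigma:S'\to S$ be a composite of open immersions and of blow-ups as in Lemma \ref{blowup}, and put $K'=K_{S'/S}$. For a locally closed subset $T\subset\sigma^{-1}(Z)$, let $\mathcal I(S',T)$ be the integral of $q^{-\ord_\gamma K'}$ over the arcs $\gamma$ on $S'$ which are centred in $T$ and satisfy $\sigma\circ\gamma\in\mathcal P_q$. We show that $\mathcal I(S',T)=O(q^{n-b})$. The case $(S',T)=(S,Z)$ is the proposition.

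Suppose that $K'$ has multiplicity at least $\nu$ at every point of $T$. If $\nu\geq b$, the claim follows from $\#T(\F_q)=O(q^{n-1})$. We use descending induction on $\nu$ and, for fixed $\nu$, induction on $\dim T$. We may therefore discard subsets of $T$ of smaller dimension. After shrinking $S'$, we may assume that $T$ is integral, regular and closed, of codimension $r\geq1$.

If $r\geq2$, let $S''\to S'$ be the blow-up of $T$, with exceptional divisor $E$. The divisor $K_{S''/S}$ is the pullback of $K'$ plus $(r-1)E$. It has multiplicity at least $\nu+1$ at every point of $E$, and $\mathcal I(S',T)=\mathcal I(S'',E)$ by Lemma \ref{blowup}. We conclude by induction.

If $r=1$, we shrink further so that $K'=(a(T)-1)T$ and each $\mathfrak a_i\O_{S'}$ is a power of the ideal of $T$. An arc with $\ord_\gamma T=j<\infty$ then has order $j\ord_T\mathfrak a_i$ along $\mathfrak a_i$. It can contribute only if $j\,a(T)\geq b$. Hence
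$$\mathcal I(S',T)\leq\sum_{j\geq 1,\ j\,a(T)\geq b}\#T(\F_q)\,q^{-(j-1)}\,q^{-j(a(T)-1)}=O(q^{n-b}).\qedhere$$
\end{proof}

\section{The relative dimension $1$ case}
The next proposition converts a deformation over the residue field into a rational equivalence over $K$.

\begin{proposition}\label{curves}
Let $\T$ be a connected smooth affine curve over $A$ with irreducible special fibre $T$. Let $C$ be the smooth compactification of $\T_K$, and let $T'\subset T$ be a dense open subset. Then every $\sigma_0\in\T(A)$ is linearly equivalent on $C$ to an integral combination of sections $\sigma\in\T(A)$ which reduce into $T'$.
\end{proposition}
\begin{proof}
Let $\Omega$ be the set of sections which reduce into $T'$. It is a non-empty open subset of $C(K)$. In particular $C$ is geometrically connected, and we may assume that its genus $g$ is positive. Let $J$ be its Jacobian and $\mathcal J$ the N\'eron model of $J$ over $A$. Fix $\sigma_1\in\Omega$. By the N\'eron mapping property, $\sigma\mapsto[\sigma]-[\sigma_1]$ extends to a morphism $\iota:\T\to\mathcal J$. Let $H\subset\mathcal J(A)=J(K)$ be the subgroup generated by $\iota(\Omega)$. We must show that $\iota(\sigma_0)\in H$.

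The sum map $C^g\to J$ is generically \'etale and $\Omega^g$ is Zariski dense. Since $K$ is henselian, \'etale maps are open on $K$-points. So $H$ contains a non-empty open set, and is an open subgroup. Thus $H$ contains the kernel of $\mathcal J(A)\to\mathcal J(A/\pi^r)$ for some $r\geq 1$.

Now apply the Greenberg functor $\Gr_r$ (\cite{Gr61}, \cite[\S9.6]{BLR}). The group $\mathcal J(A/\pi^r)$ is the group of $k$-points of the algebraic group $\Gr_r(\mathcal J)$. The variety $\Gr_r(\T)$ is an iterated affine bundle over $T$, and is therefore irreducible. Let $G'\subset\Gr_r(\T)$ be the preimage of $T'$. By Hensel's lemma, $\Omega$ surjects onto $G'(k)$.

The image of $H$ in $\Gr_r(\mathcal J)(k)$ is thus generated by the image of an irreducible variety, and this image contains $0$. Such a subgroup is closed \cite[Ch.~I, Prop.~2.2]{Bo91}. Its preimage in $\Gr_r(\T)(k)$ is closed and contains the dense subset $G'(k)$. Hence it contains the class of $\sigma_0$, and $\iota(\sigma_0)\in H$.
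\end{proof}

\section{Thickened multisections}
We need an explicit form of Greenberg's equations, together with a comparison to the equations of a jet scheme. A bar denotes reduction to $k$. For a polynomial $G(y_1,\dots,y_l)$ and an integer $M\geq 1$, define polynomials $G^{(i)}(t)$ by expanding in an indeterminate $\theta$:
$$G\Big(\sum_{i<M}t_{1i}\theta^i,\dots,\sum_{i<M}t_{li}\theta^i\Big)=\sum_iG^{(i)}(t)\,\theta^i.$$
If $t_{\beta i}$ has weight $i$, then $G^{(i)}$ is homogeneous of weight $i$.

\begin{lemma}\label{greenberg}
Let $B$ be the valuation ring of a finite extension of $K$, with uniformiser $s$, and let $G\in B[y_1,\dots,y_l]$. For every sufficiently large $\nu\geq M$ there are $h_0,\dots,h_{M-1}\in B[\tau_{\beta i}]$ such that, under the substitution $y_\beta=\sum_{i<M}\tau_{\beta i}^{p^\nu}s^i$,
$$G(y)\equiv\sum_{i<M}h_i^{p^M}s^i\pmod{s^M}.$$
If $\tau_{\beta i}$ has weight $i$, all monomials of $\bar h_i^{\,p^M}-\bar G^{(i)}(\tau^{p^\nu})$ have weight less than $ip^\nu$.
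\end{lemma}
\begin{proof}
We work in $B[t_{\beta i}^{1/p^\infty}]$, where $G(y)=\sum_iG^{(i)}s^i$. Put $r_0=0$. Suppose that $r_i$ has been constructed and that all its monomials have weight less than $i$. Take the $p^M$-th root of the reduction of $G^{(i)}+r_i$ term by term, and lift the coefficients to $B$. This gives $h_i$ with
$$G^{(i)}+r_i=h_i^{p^M}+s\,r_{i+1},$$
where all monomials of $r_{i+1}$ have weight at most $i$. Multiply by $s^i$ and sum over $i<M$. Finally, choose $\nu$ so that all $h_i$ are polynomials in $\tau=t^{1/p^\nu}$.
\end{proof}

We record two consequences.
\begin{enumerate}
\item[(G1)] For $\tau\in B^{lM}$, the class of $y$ modulo $s^M$ depends only on $\bar\tau$. This gives a bijection $k^{lM}\to(B/s^M)^l$.
\item[(G2)] Let $R$ be a $B$-algebra and $\tau\in R^{lM}$. If all $h_i(\tau)$ lie in $sR$, then $G(y)\in s^MR$. For $R=B$ the converse holds as well: if $i$ is the first index for which $h_i(\tau)$ is a unit, then $G(y)$ has valuation $i$.
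\end{enumerate}

For the rest of this section we fix a chart $U=V(f_1,\dots,f_c)\subset\A^N_A$, a closed subset $Z\subset U_1$ and an integer $m\geq1$. We put $n=N+1$. Since $U_K$ is smooth of codimension $c$, the Jacobian matrix $Df$ has a right inverse over $\O(U_K)$. Since $U$ is flat, there are $\rho\geq1$ and an $N\times c$ matrix $\Lambda$ of polynomials over $A$ with
\begin{equation}\label{jac}
Df\cdot\Lambda\equiv\pi^\rho\cdot\mathrm{Id}\pmod I.
\end{equation}
We set $e=2\rho+1$.

\begin{definition}
A \emph{multisection} over an $A$-algebra $R$ is a pair $(P,z)$ such that $P\in R[s]$ is monic of degree $m$, $z\in R[s]^N$ has entries of degree less than $m$, and $f_j(z)\equiv0\pmod P$ for all $j$. It defines a morphism $\Spec R[s]/(P)\to U$. A multisection over $A/\pi^e$ is called \emph{thickened}.
\end{definition}

Multisections are the solutions of $cm$ polynomial equations in the $nm$ coefficients of $(P,z)$. Apply Lemma \ref{greenberg} to these equations, with $B=A$, uniformiser $\pi$ and $M=e$. It identifies the thickened multisections with the zeros of $cem$ polynomials on $\A^{nem}_k$. We consider the subsets
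$$V_Z^\circ\subset V_Z\subset V\subset\A_k^{nem}$$
defined as follows.
\begin{itemize}
\item $V$ is the closed set of thickened multisections with $\bar P(0)=0$.
\item $V_Z\subset V$ is the closed subset on which $\bar P=s^m$ and $\bar z(0)\in Z$.
\item $V_Z^\circ\subset V_Z$ is the open subset on which $P$ is Eisenstein.
\end{itemize}
As $V$ is cut out by $cem+1$ equations, each irreducible component $W$ of $V$ satisfies
\begin{equation}\label{lower}
\dim W\geq(n-c)em-1.
\end{equation}

\begin{keylemma}\label{key}
Assume one of the following conditions.
\begin{enumerate}
\item[(A)] If $E$ is a prime divisor over $\A^N_A$ centred in $Z$ and $j\geq 1$ satisfies $j\,m(E)=m$, then $j\,a_X(E)\geq2$.
\item[(B)] There is an integer $\delta\geq0$ with $m+\delta\geq2$ such that $a(E)-c\ord_E(\bar I)\geq\delta$ for every prime divisor $E$ over $\A^N_k$ centred in $Z$.
\end{enumerate}
Then $\dim V_Z^\circ\leq(n-c)em-2$.
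\end{keylemma}
\begin{proof}
Choose a finite unramified extension of $K_0$, with ring of integers $O$, over which the $f_j$ and $Z$ are defined. We use the notation of Section \ref{arcs}. Under (G1), points with coordinates in $\F_q$ correspond to multisections over $O_q/\pi^e$. By the Lang--Weil estimate, an algebraic set with $O(q^d)$ points over $\F_q$, as $q$ runs through the powers of $q_0$, has dimension at most $d$.

Assume (A). Lift a point of $V_Z^\circ(\F_q)$ to a pair $(P,z)$ over $O_q$. Then $B=O_q[s]/(P)$ is a discrete valuation ring with uniformiser $s$, and $s^{em}B=\pi^eB$. The vector $z$ defines an arc $\gamma$ on $S=\A^N_O$, centred in $Z$, with
$$\ord_\gamma\pi=m,\qquad\ord_\gamma I\geq em.$$
Let $\mathcal P_q$ be the set of all arcs with these properties. Membership in $\mathcal P_q$ depends only on the $(em-1)$-jet. The $(em-1)$-jet of $\gamma$ determines the ideal $(P,\pi^e)\subset O_q[s]$, and hence both $P$ and $z$ modulo $\pi^e$. Therefore
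$$\#V_Z^\circ(\F_q)\leq q^{n(em-1)}\mu_S(\mathcal P_q).$$
Let $E$ be a divisor over $S$ centred in $Z$ with $j\ord_E\pi=m$ and $j\ord_EI\geq em$. Orders and log discrepancies are unchanged by the ind-\'etale extension $O\to A$. So (A) gives
$$j\,a(E)=j\,a_X(E)+cj\ord_E(I)\geq2+cem.$$
By Proposition \ref{count}, $\mu_S(\mathcal P_q)=O(q^{n-cem-2})$. Thus $\#V_Z^\circ(\F_q)=O(q^{(n-c)em-2})$, as required.

Assume (B), and put $M=em$. The Eisenstein polynomials modulo $\pi^e$ form a variety of dimension $M-m$. It suffices to show that each fibre $\Phi$ of $V_Z^\circ$ over this variety satisfies
\begin{equation}\label{fibre}
\dim\Phi\leq(N-c)M-\delta,
\end{equation}
for then $\dim V_Z^\circ\leq(n-c)M-m-\delta$.

We first treat the analogue in characteristic $p$. Let $\Phi_0\subset\A_k^{NM}$ be the set of $z\in(k[s]/s^M)^N$ with $\bar f(z)=0$ and $z(0)\in Z$. Apply Proposition \ref{count} to $\A^N_{\F_{q_0}}$, the condition $\ord_\gamma\bar I\geq M$, and $b=cM+\delta$. It gives $\#\Phi_0(\F_q)=O(q^{N(M-1)+N-b})$. Hence $\dim\Phi_0\leq(N-c)M-\delta$.

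Now let $\Phi$ be the fibre over an Eisenstein polynomial $P\in A[s]$, and put $B=A[s]/(P)$. Then $\Phi$ is the set of $z\in(B/s^M)^N$ with $f(z)=0$ and $\bar z\in Z$. Lemma \ref{greenberg}, applied over $B$, identifies the same set with a closed subset $\Phi'\subset\A^{NM}_k$. If $P$ is defined over $O_q$, then $\Phi$ and $\Phi'$ have the same number of $\F_q$-points. So they have the same dimension.

Let $\mathbb G_m$ act on $\A_k^{NM}$ with the weights of Lemma \ref{greenberg}, and let $\Psi$ be an irreducible component of $\Phi'$. The closure of
$$\{(u,u\cdot\tau)\mid u\in\mathbb G_m,\ \tau\in\Psi\}\subset\A_k^1\times\A^{NM}_k$$
is irreducible of dimension $\dim\Psi+1$. It meets the hyperplane $u=0$, because the weights are non-negative. The intersection therefore has dimension $\dim\Psi$. By the last assertion of Lemma \ref{greenberg}, all $\bar f_j^{(i)}(\tau^{p^\nu})$ with $i<M$ vanish on this intersection. The condition $\bar z\in Z$ involves only coordinates of weight zero, so it holds there too. Hence $\tau\mapsto\tau^{p^\nu}$ maps the intersection injectively into $\Phi_0$. This proves \eqref{fibre}.
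\end{proof}

We now algebraize a one-parameter family of thickened multisections, keeping one member fixed exactly. The tool is Newton's method in the form used by Tougeron and Elkik \cite{El73}.

\begin{proposition}\label{algebraization}
Let $T$ be a smooth connected affine curve over $k$, let $t_0\in T(k)$, and let $\phi:T\to V$ be a morphism. Let $(P_0,z_0)$ be a multisection over $A$ which reduces to $\phi(t_0)$ modulo $\pi^e$. After shrinking $T$ around $t_0$, there are a connected smooth affine curve $\T$ over $A$ with special fibre $T$, a section $\sigma_0\in\T(A)$ through $t_0$, and a multisection $(P,z)$ over $\O(\T)$ such that
\begin{enumerate}
\item $\sigma_0^*(P,z)=(P_0,z_0)$;
\item for every $t\in T(k)$, the value of $(P,z)$ at $t$ is the reduction of $\phi(t)$ modulo $\pi$.
\end{enumerate}
\end{proposition}
\begin{proof}
After shrinking, $T$ has a standard smooth presentation, which we lift to $A$. Let $R$ be the henselisation of this lift along $\pi$. Choose a section $\sigma_0:R\to A$ through $t_0$, with kernel $\mathfrak j$.

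Lift the coordinates of $\phi$ to $R$. By (G2) we obtain a pair $(P,z)$ over $R$ with $f(z)\in\pi^eD^c$, where $D=R[s]/(P)$. By (G1), $\sigma_0^*(P,z)\equiv(P_0,z_0)$ modulo $\pi^e$. After adding constants in $\pi^eA$ to the coefficients, we may assume equality. Then the entries of $f(z)$ lie in $\pi^eD\cap\mathfrak jD$. This ideal is $\pi^e\mathfrak jD$, since $D/\mathfrak jD=A[s]/(P_0)$ is torsion free. So we can write $f(z)=\pi^{2\rho}g$, where $g$ has entries in $\pi\mathfrak jD$.

The ring $D$ is finite over $R$, so it is henselian along $\pi D$ and along the smaller ideal $\pi\mathfrak jD$. By \eqref{jac}, $Df(z)\Lambda(z)$ is $\pi^\rho$ times a matrix congruent to the identity modulo $\pi$. That matrix is invertible, so there is a matrix $\Lambda'$ over $D$ with $Df(z)\Lambda'=\pi^\rho\cdot\mathrm{Id}$. Taylor expansion gives
$$f(z+\pi^\rho\Lambda'y)=\pi^{2\rho}\big(g+y+Q(y)\big),$$
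where all terms of $Q$ have degree at least $2$ in $y=(y_1,\dots,y_c)$. Modulo $\pi\mathfrak jD$, the system $g+y+Q(y)=0$ has the solution $y=0$, and its Jacobian there is the identity. This solution lifts to $D$.

Replace $z$ by $z+\pi^\rho\Lambda'y$. This changes nothing modulo $\pi$ or modulo $\mathfrak j$, and gives a multisection over $R$. It is defined over an affine \'etale neighbourhood of $T$ in the chosen lift. We take for $\T$ the connected component containing $T$.
\end{proof}

\section{Main theorem}
We return to the scheme $X$ of the introduction.

\begin{proposition}\label{break}
Let $Z\subset X_1$ be closed, and let $x\in X_K$ be a closed point of degree $m$ which specialises into $Z$. Assume that in each chart the preimage of $Z$ satisfies condition {\rm(A)} or {\rm(B)} of Key lemma \ref{key} for this $m$. Then $x$ is rationally equivalent to an integral combination of closed points of degree at most $m$, each of which has degree less than $m$ or specialises outside $Z$.
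\end{proposition}
\begin{proof}
The extension $K(x)/K$ is totally ramified. Its valuation ring is therefore $B=A[s]/(P_0)$, with $P_0$ Eisenstein of degree $m$. By properness, $x$ extends to a morphism $\Spec B\to X$. As $B$ is strictly henselian, this lifts to a chart $U$. We write $Z$ also for its preimage in $U$. We obtain a multisection $(P_0,z_0)$ over $A$, whose reduction modulo $\pi^e$ is a point $v_0\in V_Z^\circ$.

Let $W$ be an irreducible component of $V$ through $v_0$. If $W$ were contained in $V_Z$, then $W\cap V_Z^\circ$ would be dense in $W$. This contradicts \eqref{lower} and Key lemma \ref{key}. Hence there is an integral curve in $W$ which passes through $v_0$ and is not contained in $V_Z$. Let $\phi:T\to V$ be its normalisation, let $t_0$ be a point over $v_0$, and put $T'=T\setminus\phi^{-1}(V_Z)$.

Proposition \ref{algebraization} gives $\T$, $\sigma_0$ and $(P,z)$. Thus we have a finite flat $\T$-scheme $\mathcal D=\Spec\O(\T)[s]/(P)$ of degree $m$ and a morphism $\mathcal D\to X$. For $\sigma\in\T(A)$, let $\zeta_\sigma$ be the push-forward to $X_K$ of the cycle of the generic fibre of $\sigma^*\mathcal D$. It is an effective zero-cycle of degree $m$, and $\zeta_{\sigma_0}=[x]$.

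Let $C$ be the smooth compactification of $\T_K$. Push the cycle $[\mathcal D_K]$ forward to $\T_K\times X_K$ and take its closure in $C\times X_K$. This correspondence induces a homomorphism $\CH_0(C)\to\CH_0(X_K)$ which sends $[\sigma]$ to $\zeta_\sigma$. By Proposition \ref{curves}, $[x]$ is therefore an integral combination of cycles $\zeta_\sigma$ for which $\sigma$ reduces into $T'$.

Consider such a $\sigma$, and write $(P_\sigma,z_\sigma)=\sigma^*(P,z)$. We have $\bar P_\sigma(0)=0$. If $\bar P_\sigma\neq s^m$, then $\bar P_\sigma$ has two distinct roots. So $P_\sigma$ is reducible by Hensel's lemma, and every point of $\zeta_\sigma$ has degree less than $m$. If $\bar P_\sigma=s^m$, then every point of $\zeta_\sigma$ specialises to the image of $\bar z_\sigma(0)$. This lies outside $Z$ by the definition of $T'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Since $\lambda(X)>0$, every integer $a_X(E)$ is at least $1$. Let $\mathcal M$ be the set of the numbers $m(E)$ with $a_X(E)=1$. Its elements are at most $1/\lambda(X)$. If $m\notin\mathcal M$, then condition (A) holds for $Z=X_1$, because $j\,a_X(E)=1$ forces $j=a_X(E)=1$. By Proposition \ref{break}, every point of degree $m$ is then equivalent to a combination of points of smaller degree. We conclude by induction on the degree.

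(2) Condition (A) holds for $Z$ and every $m$. Apply Proposition \ref{break} and induct on the degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fpure}]
We use Zariski open charts. In a chart, put $F=\bar f_1\cdots\bar f_c$. Let $E$ be a prime divisor over $\A^N_k$ centred in $U_1$, and let $\mathfrak m$ be the maximal ideal of a closed point of its centre.

(1) By Fedder's criterion \cite[Prop.~2.1]{Fe83}, $F^{p-1}\notin\mathfrak m^{[p]}$. So the pair $(\A^N_k,\dv F)$ is $F$-pure at $\mathfrak m$. It is then log canonical at $\mathfrak m$ by \cite[Thm.~3.3]{HW02}. Hence
$$a(E)\geq\ord_E(F)\geq c\ord_E(\bar I).$$
Thus (B) holds with $Z=X_1$ and $\delta=0$ for all $m\geq2$. Proposition \ref{break} and induction on the degree give the claim.

(2) An $F$-finite $F$-rational Gorenstein ring is strongly $F$-regular \cite{HH89,HH94}, and in particular normal and $F$-pure. By (1) it remains to move rational points away from $Z=X_1\setminus Y$.

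Let $E$ be centred in $Z$. Choose a polynomial $g$ which vanishes on $Z\cap U_1$ but on no component of $U_1$. By Glassbrenner's criterion \cite{Gl96}, $gF^{Q-1}\notin\mathfrak m^{[Q]}$ for some power $Q>1$ of $p$. So the pair $(\A^N_k,\dv F+\frac1{Q-1}\dv g)$ is $F$-pure at $\mathfrak m$, and hence log canonical there. It follows that
$$a(E)-c\ord_E(\bar I)\geq\frac{\ord_E(g)}{Q-1}>0.$$
The left side is an integer. Thus (B) holds with $\delta=1$ and $m=1$, and Proposition \ref{break} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kollar}]
The scheme $X_1$ is normal and connected, hence irreducible. Let $X^{\mathrm{sm}}$ be the smooth locus of $X$ over $A$. Let $H$ be the $A$-scheme of very free morphisms from $\PP^1$ to $X^{\mathrm{sm}}$. Evaluation at $0$ and $\infty$ is a smooth morphism $H\to X^{\mathrm{sm}}\times_AX^{\mathrm{sm}}$ (see \cite[II.1.7, II.3.5]{Ko96}). By assumption, its image meets $X_1\times X_1$ in a dense open subset $W$. By Hensel's lemma, two sections whose reductions form a point of $W$ are joined by a rational curve over $K$. They are therefore rationally equivalent.

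Let $Y$ be the image of $W$ under the first projection. For $y,y'\in Y(k)$ there is a $y''$ such that $(y,y'')$ and $(y',y'')$ lie in $W$, and $y''$ lifts to a section. So all sections which reduce into $Y$ have the same class in $\CH_0(X_K)$. This class has degree $1$, and it generates by Theorem \ref{fpure}(2).
\end{proof}

\begin{remark}
The bound $1/\lambda(X)$ is attained. Take $X=\Spec A[y]/(\pi-y^m)$ with $m\geq2$. The regular curves $\pi=y^m$ and $\pi=0$ on $\A^1_A$ have contact of order $m$, so $\lambda(X)=1/m$. The only point of $X_K$ has degree $m$. Taking products with $\PP^d_A$ gives examples in every dimension.
\end{remark}

\section{Open problems}\label{open}
Suppose that $X$ is defined over the ring of integers of $K_0$ and that $\lambda(X)>0$. By Theorem \ref{main}, every zero-cycle on $X_{K_0}$ becomes equivalent, over some finite unramified extension, to a cycle whose points have ramification index at most $1/\lambda(X)$. The extension depends on the cycle. It enters in the proof of Proposition \ref{break}: the point $v_0$ may be rational over the finite residue field while Frobenius permutes the branches of $V$ through it. Taking norms then recovers only a multiple of the given cycle.

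\begin{quest}
If $\lambda(X)>0$, is $\CH_0(X_{K_0})$ generated by closed points of bounded ramification index?
\end{quest}

The second gap between our results and Question \ref{CT} is the hypothesis on the model. The lower bound \eqref{lower} rests on the complete intersection property. We do not know a substitute for it on a general log terminal scheme.

\begin{quest}
Does Theorem \ref{fpure}(1) hold for $F$-pure special fibres which are Gorenstein, but not local complete intersections?
\end{quest}

\end{document}
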